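\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\partial_\infty}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Lk}{\mathrm{Lk}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[The duality condition for Riemannian polyhedra]{The duality condition for Riemannian polyhedra of non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a geodesically complete $\CAT(0)$ complex, of any dimension, whose simplices carry smooth Riemannian metrics. We prove that every closed, cocompact, unimodular group of automorphisms of $X$ satisfies the duality condition. This answers a question of Ballmann for these spaces. As a consequence, $X$ is a symmetric space, a Euclidean building or a product unless its geodesic flow is topologically transitive, and the Tits alternatives of Ballmann and Stadler hold for $X$ without their recurrence hypothesis.
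\end{abstract}
\maketitle

\section{Introduction}

A group acting geometrically (that is, properly and cocompactly) on a $\CAT(0)$ space is expected to be virtually abelian or to contain a non-abelian free group, in analogy with the theorem of Tits on linear groups \cite{tits}. This is known for cube complexes \cite{SW} and for complexes of dimension two \cite{BB95,OP}. Le Bars, L\'ecureux and Schillewaert \cite{LLS} proved a version for non-elementary actions on buildings of type $\tilde A_2$.

For general spaces, the available results go through the dynamics of the geodesic flow, and they require a recurrence hypothesis. Let $G$ act by isometries on a proper $\CAT(0)$ space $X$, and let $o\in X$. Two points $\xi,\eta\in\bd X$ are \emph{$G$-dual} if there are $g_n\in G$ with $g_no\to\xi$ and $g_n^{-1}o\to\eta$. The group satisfies the \emph{duality condition} of Chen and Eberlein \cite{CE} if the endpoints of every geodesic line are $G$-dual. When $X$ is geodesically complete, this means that every geodesic is non-wandering modulo $G$ \cite[Corollary III.1.4]{ballmann}.

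For a closed manifold, the duality condition follows from Poincar\'e recurrence. Ballmann asked whether it holds for every geometric action on a geodesically complete $\CAT(0)$ space \cite[Chapter III, Question 1.6]{ballmann}. The answer is positive for two-dimensional piecewise smooth complexes, by the work of Ballmann and Brin \cite{BB95}. The closely related rank rigidity conjecture has been verified for three-dimensional piecewise Euclidean complexes \cite{BB00}, for cube complexes \cite{CS}, and for spaces without $3$-flats \cite{stadler3}.

Our first theorem answers Ballmann's question for piecewise smooth complexes of every dimension. A \emph{Riemannian polyhedron} is a connected, locally finite simplicial complex with a smooth Riemannian metric on each closed simplex, compatible with restriction to faces. It carries the induced length metric, and $\Aut(X)$ is the group of isometries that permute the simplices. The curvature of the simplices may vary, faces need not be totally geodesic, and maximal simplices may have different dimensions.

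\begin{thmi}\label{thm:duality}
Let $X$ be a geodesically complete $\CAT(0)$ Riemannian polyhedron, and let $G$ be a closed unimodular subgroup of $\Aut(X)$ acting cocompactly. Then $G$ satisfies the duality condition.
\end{thmi}

\begin{rem}
Discrete groups are unimodular, so the theorem covers geometric actions by automorphisms. Unimodularity cannot be omitted: consider the stabilizer of an end of a regular tree.
\end{rem}

Together with results of Stadler \cite{stadler} and Ballmann \cite{ballmann}, this has the following two consequences. A geodesic line has \emph{rank one} if it does not bound a flat half-plane.

\begin{thmi}\label{thm:rigidity}
Let $X$ and $G$ be as in Theorem \ref{thm:duality}. Suppose that $X$ is neither a Riemannian symmetric space, nor a Euclidean building, nor a non-trivial product. Then the geodesic flow of $X$ has a dense orbit modulo $G$. If moreover the Tits boundary has a non-empty relatively compact open subset, then $X$ contains a $G$-periodic geodesic of rank one.
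\end{thmi}

\begin{thmi}\label{thm:tits}
Let $\Gamma$ act geometrically by automorphisms on a geodesically complete $\CAT(0)$ Riemannian polyhedron $X$. Suppose that $X$ contains a geodesic of rank one, or that $\Gamma$ has finite Morse rank in the sense of \cite{stadler}. Then $\Gamma$ is virtually abelian or contains a non-abelian free group.
\end{thmi}

\begin{rem}
These results fall short of the full conjectures in two respects. We do not treat $\CAT(0)$ spaces without a piecewise smooth structure. We also do not exclude the possibility that the geodesic flow is transitive while every geodesic bounds a flat half-plane, which is why Theorem \ref{thm:tits} keeps a hypothesis.
\end{rem}

Theorem \ref{thm:duality} is deduced from a statement about Busemann functions. Let $N\subset\bd X$ be non-empty, closed and $G$-invariant. Write $b_n$ for a Busemann function of $n\in N$, and put
\[
u(x,y)=\max_{n\in N}\,\big(b_n(x)-b_n(y)\big).
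\]
The \emph{slope} of a geodesic $c$ on $[s,t]$ is $u(c(s),c(t))/(t-s)$. Since Busemann functions are convex, slopes can only decrease along $c$.

\begin{thmi}\label{thm:slope}
Let $X$ and $G$ be as in Theorem \ref{thm:duality}. For every $N$ as above, the slope is constant along every geodesic of $X$.
\end{thmi}

The Liouville measure, introduced for polyhedra in \cite{BB95}, shows that the slope cannot drop inside a maximal simplex. It does not see the geodesics that meet faces of codimension two, although these join an open set of pairs of points in general. At such faces there is a real local obstruction. The incidence graph of a finite linear space, with edges of length $\pi/3$, is a $\CAT(1)$ graph across which the slope can drop if two of its lines are disjoint.

We show that obstructions of this kind are the only ones. We then remove them by a second flux computation, carried out on the faces where $X$ branches. The local flux has a sign because of the inequality behind the theorem of de Bruijn and Erd\H{o}s \cite{dBE}: a point has at least as many lines through it as there are points on a line missing it. The study of invariant sets through antipodes goes back to Eberlein \cite{eberlein}, and the submetry used in Section \ref{sec:links} is a variant of a construction of Lytchak \cite{lytchak}.

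\section{Riemannian polyhedra}

From now on $X$, $G$ and $N$ are as in Theorem \ref{thm:slope}, and $X$ is not a point. We refer to \cite{BH} for general facts on curvature bounds.

\subsection{Links}

By a \emph{link} we mean a finite piecewise spherical complex $L$ that is $\CAT(1)$, in which every local geodesic extends and every point has an antipode. Here $|vw|$ is the length metric, infinite between different components, and $v,w$ are \emph{antipodes} if $|vw|\geq\pi$. In a link, \emph{geodesic} means unit speed local geodesic. The space of directions $\Sigma_v$ at a point $v\in L$ is again a link, and a neighbourhood of $v$ is a spherical cone over it. We use three standard facts.
\begin{enumerate}
\item[(L1)] Geodesics of length at most $\pi$ are shortest paths. Shortest paths of length less than $\pi$ are unique. Closed geodesics have length at least $2\pi$.
\item[(L2)] If $|va|,|vb|<\pi$, then $|ab|$ is at least the distance between the ends of the hinge in the round sphere with the same side lengths and angle.
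\item[(L3)] If $\eta\in\Sigma_v$ has a single antipode, then $\Sigma_v$ is the suspension of a link $\Lambda$, with $\eta$ as a tip \cite[Lemma 4.1]{lytchak}. A neighbourhood of $v$ is then isometric to a neighbourhood of a point of $S^1$ in the join $S^1*\Lambda$.
\end{enumerate}
A geodesic \emph{branches} at a given time if its directions there have more than one antipode.

The \emph{degree} of a link is the number of its isolated points plus twice the number of its other components. For $v\in L$, let $\deg v$ be the degree of $\Sigma_v$, and put
\[
\omega(v)=\deg v\,(\deg v-2).
\]
Thus $\omega(v)\neq0$ exactly when $\Sigma_v$ is disconnected and different from $S^0$. Such a point is a vertex of $L$, and we call it a \emph{branch point}. For a simplex $\tau$ of $X$, we define $\deg\tau$ and $\omega(\tau)$ in the same way from its combinatorial link.

\subsection{Tangent cones}

Let $x$ lie in the interior of a simplex $F$. For a simplex $\sigma\supset F$, let $C_x\sigma\subset T_x\sigma$ be the cone of vectors pointing into $\sigma$. Gluing these Euclidean cones gives a piecewise Euclidean cone $C_x$. Affine coordinates define a chart $e_x$ from a neighbourhood of the apex of $C_x$ to a neighbourhood of $x$, which changes lengths by a factor $1+O(r)$ on the ball of radius $r$. Hence $C_x$ is the limit of the rescalings of $(X,x)$, and is the tangent cone of $X$ at $x$ (see \cite{LN}). In particular, a geodesic $c$ issuing from $x$ satisfies $d(c(t),e_x(tv))=o(t)$ for a unique unit vector $v$, and every unit vector occurs.

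There is an orthogonal splitting $C_x=T_xF\times\mathrm{Cone}(\Lk_x)$. Here $\Lk_x$ is a link whose combinatorics are those of the link of $F$, and whose metric depends continuously on $x$. We write vectors as $f+rv$, with $f\in T_xF$, $r\geq0$ and $v\in\Lk_x$. For $r>0$, the vectors antipodal to $f+rv$ and of the same length are the $-f+rw$ with $|vw|\geq\pi$.

\subsection{Slopes}

The function $u$ is $G$-invariant and $1$-Lipschitz in each variable. For $v\in C_x$ put
\[
h^+(v)=\lim_{t\downarrow0}\frac{u(x,e_x(tv))}{t},\qquad h^-(v)=\lim_{t\downarrow0}\frac{u(e_x(tv),x)}{t}.
\]
The limits exist because slopes are monotone. These functions are homogeneous and $1$-Lipschitz on $C_x$.

Let $c$ be a geodesic, with forward and backward directions $\dot c^+$ and $\dot c^-$. Put $\varphi^\pm(t)=h^\pm(\dot c^\pm(t))$. For $s<t$ we have
\begin{equation}\label{eq:mono}
\varphi^-(s)\geq\varphi^+(s)\geq\frac{u(c(s),c(t))}{t-s}\geq\varphi^-(t).
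\end{equation}
Being a supremum of continuous functions and non-increasing, $\varphi^+$ is right continuous. Similarly $\varphi^-$ is left continuous, so it is the left limit of $\varphi^+$. In particular $h^+(v)\leq h^-(w)$ for antipodal unit vectors $v,w\in C_x$. We call $x$ \emph{balanced} if equality holds for all such pairs. The slope of a geodesic does not jump at a balanced point.

\subsection{Mass transport}

Let $\mu$ be a Haar measure on $G$. Stabilizers of simplices are compact and open. Let $\psi(F,\tau)$ be a $G$-invariant function of pairs $F\subset\tau$, where $\dim F=d$ and $\dim\tau=d+1$. Then
\begin{equation}\label{eq:mtp}
\sum_{\tau \bmod G}\frac1{\mu(G_\tau)}\sum_{F\subset\tau}\psi(F,\tau)=\sum_{F \bmod G}\frac1{\mu(G_F)}\sum_{\tau\supset F}\psi(F,\tau).
\end{equation}
Indeed, both sides are the sum of $\psi(F,\tau)/\mu(G_F\cap G_\tau)$ over the orbits of pairs. This is the mass transport principle \cite{BLPS}, and it is our only use of unimodularity.

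\subsection{Reduction: constant slopes}

\begin{proof}[Proof of Theorem \ref{thm:duality}, assuming Theorem \ref{thm:slope}]
Let $c$ be a line from $\eta$ to $\xi$, and let $N$ be the set of points that are $G$-dual to $\eta$. This set is closed and $G$-invariant. Choose $g_n\in G$ such that the points $g_nc(-n)$ stay in a bounded set. Along a subsequence, the lines $t\mapsto g_nc(t-n)$ converge to a line $c_\infty$. Then $g_n^{-1}o\to\eta$ and $g_no\to c_\infty(+\infty)$, so $c_\infty(+\infty)\in N$.

It follows that $c_\infty$ has slope $1$. By continuity and invariance of $u$, the slope of $c$ on $[-n,-n+1]$ tends to $1$ along the subsequence. By Theorem \ref{thm:slope}, $c$ has slope $1$ everywhere. So for every $t>0$ there is a ray from $c(0)$ to a point of $N$ that contains $c([0,t])$. As $N$ is closed, $\xi\in N$.
\end{proof}

\section{Antipodes in links}\label{sec:links}

In this section $L$ is a connected link of positive dimension. Our goal is the following inequality.

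\begin{prop}\label{prop:link}
Let $g,g^*:L\to\R$ be continuous. Suppose that $g(v)\leq g^*(w)$ whenever $|vw|\geq\pi$, with equality whenever $|vw|=\pi$. Then
\[
\Phi:=\sum_{v\in L}\omega(v)\big(g(v)-g^*(v)\big)\geq0 .
\]
If $\Phi=0$, then $g(v)=g^*(w)$ for all antipodes $v,w$.
\end{prop}

\subsection{Types}

Consider the equivalence relation generated by the pairs of points that lie at distance exactly $\pi$ from a common point. A \emph{type} is the closure of an equivalence class.

Given $a,b\in L$, extend a shortest path from $a$ to $b$ to a complete geodesic. At time $\pi$ it reaches a point at distance $\pi$ from $a$, and at distance at most $\big||ab|-\pi\big|$ from $b$. In particular, if $|vw|=\pi$ and $v'\in L$, there is $w'$ with $|v'w'|=\pi$ and $|ww'|\leq|vv'|$. It follows that the distance to a type is constant on every type.

The types therefore partition $L$, and they form a compact geodesic space $T$. The projection $\theta:L\to T$ is a submetry: it is $1$-Lipschitz and open, and shortest paths of $T$ lift, from any point of the initial fibre, to paths of the same length. Geodesics on which $\theta$ is isometric are called \emph{horizontal}, and so are their initial directions. There is an isometric involution $*$ of $T$ with $\theta(w)=\theta(v)^*$ whenever $|vw|=\pi$, and
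\begin{equation}\label{eq:shadow}
d_T\big(\theta(b),\theta(a)^*\big)\leq\big||ab|-\pi\big|\qquad\text{for all }a,b\in L.
\end{equation}

The \emph{profile} of a geodesic $c:\R\to L$ is $\gamma=\theta\circ c$. It satisfies $\gamma(t+\pi)=\gamma(t)^*$.

\begin{lem}\label{lem:profile}
Two geodesics that agree on a non-trivial interval have the same profile.
\end{lem}

\begin{proof}
Suppose that $c$ and $c'$ agree on $[-\varepsilon,0]$. The path that follows $c$ until time $0$ and $c'$ afterwards is a geodesic. So $\gamma'(t)=\gamma(t-\pi)^*=\gamma(t)$ for $t\in[0,\pi]$, and hence for all $t$.
\end{proof}

Every direction thus has a profile. It depends continuously on the direction at a given point, since limits of geodesics are geodesics. Antipodal directions have reversed profiles, so two antipodes of the same direction have equal profiles.

\begin{lem}\label{lem:transitive}
Let $z\in L$ and $\Sigma_z=S*\Lambda$, where $S$ is a round sphere or is empty, and $\Lambda\neq S^0$. Suppose that the antipodes of some point of $\Lambda$ form a set with non-empty interior in $\Lambda$. Then all directions in $\Lambda$ have the same profile, and this profile is even.
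\end{lem}

\begin{proof}
Suppose first that $\Lambda$ is disconnected. The profile is constant on each component. If there are three components or more, any two points have a common antipode. If there are two, one of them contains a pair of antipodes $a,b$, and then $b$ and the other component are antipodal to $a$. In both cases the profile is constant.

If $\Lambda$ is connected, repeat the construction of types in $\Lambda$ with ``at least $\pi$'' in place of ``exactly $\pi$''. This gives an open map onto a connected space, and one of its fibres has non-empty interior. So there is only one fibre, and the profile is constant.

Comparing a direction with an antipode shows that the profile is even.
\end{proof}

A \emph{pole} is a point $q$ such that $\Sigma_q\neq S^0$ and all directions at $q$ have the same profile. By Lemma \ref{lem:transitive}, every branch point is a pole.

\subsection{Billiard paths}

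\begin{lem}\label{lem:interval}
Suppose that $T$ is not a point, and that the horizontal directions at some $x\in L$ have at most two profiles. Then $T$ is an interval or a circle. If they have only one profile, then $T$ is an interval with endpoint $\theta(x)$.
\end{lem}

\begin{proof}
Two shortest paths of $T$ with a common segment have lifts with a common segment. By Lemma \ref{lem:profile}, shortest paths of $T$ do not branch. By hypothesis, $T$ is the union of at most two shortest paths issuing from $\theta(x)$. As there is no branching, these can meet again only at their far endpoints.
\end{proof}

When $T$ is an interval, its endpoints are called \emph{ends}. A circle has no ends. A \emph{billiard path} in $T$ is a unit speed path that reverses its direction only at ends.

\begin{lem}\label{lem:billiard}
Suppose that $T$ is a non-trivial interval or a circle.
\begin{enumerate}
\item If $\theta(x)$ is not an end, there are exactly two horizontal directions at $x$, one for each direction of $T$. Each is the only antipode of the other.
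\item Let $c$ be a geodesic with profile $\gamma$, and let $J$ be an open interval. Suppose that for each $t\in J$ we have $\theta=\gamma\circ\rho$ near $c(t)$, where $\rho$ is $1$-Lipschitz and $\rho(c(t))=t$. Then $\gamma$ is a billiard path on $J$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) There are horizontal directions $\eta$ and $\zeta$ going opposite ways in $T$. Any two such directions are antipodal, since $\theta$ is $1$-Lipschitz. By Lemma \ref{lem:profile}, every antipode of $\eta$ is horizontal and goes the same way as $\zeta$. Suppose that $\eta'\neq\eta$ is horizontal and goes the same way as $\eta$. Some antipode $\zeta'$ of $\eta$ satisfies $|\zeta'\eta'|<\pi$: take $\eta'$ itself, or extend the shortest path from $\eta$ to $\eta'$. But $\zeta'$ and $\eta'$ go opposite ways, a contradiction. The same argument applies to $\zeta$.

(2) Along a short horizontal segment issuing from $c(t)$, the function $\rho$ must change at unit speed. So each direction of $T$ at $\gamma(t)$ is followed by $\gamma$, at unit speed, on one side of $t$. If $\gamma(t)$ is not an end, $\gamma$ is therefore isometric near $t$. If it is an end, then on one side of $t$ the path $\gamma$ runs until it reaches the other end or $J$ is exhausted. Hence the times at which $\gamma$ is at an end are isolated.
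\end{proof}

\subsection{Existence of a pole}

\begin{lem}\label{lem:pole}
Suppose that $*$ is non-trivial, that $L$ is not a circle, and that $L$ has diameter greater than $\pi$. Then $L$ has a pole.
\end{lem}

\begin{proof}
If some maximal cell of $L$ is an edge, following it leads to a branch point. So assume that all maximal cells have dimension at least two. Call a point \emph{smooth} if its space of directions is a round sphere. The smooth points form a dense open set, locally isometric to round spheres.

\smallskip
\emph{Step 1: a family of geodesics with a common profile.} Let $x=c(t)$ be a smooth interior point of a shortest path $c$ that is defined at time $t-\pi$, and put $a=c(t-\pi)$. For $x'$ near $x$ and small $\varepsilon>0$,
\[
\varepsilon-|c(t+\varepsilon)\,x'|\ \leq\ |ax'|-\pi\ \leq\ |c(t-\varepsilon)\,x'|-\varepsilon .
\]
So $|a\,\cdot\,|$ is differentiable at $x$, with gradient $\dot c(t)$. By \eqref{eq:shadow}, every horizontal direction at $x$ is tangent to $c$. The same holds if $c$ is defined at time $t+\pi$. Since there are smooth points at distance greater than $\pi$, Lemma \ref{lem:interval} shows that $T$ is an interval or a circle.

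Choose a smooth point $w$ and an open set $U$ of smooth points, of some dimension $k\geq2$, such that $\rho:=|w\,\cdot\,|$ exceeds $\pi$ on $U$. We may assume that neither $\theta(w)$ nor any point of $\theta(U)$ is an end. By the previous paragraph, every shortest path from $w$ to $U$ is horizontal near both of its endpoints. So it starts in one of two directions.

The two corresponding subsets of $U$ are closed. After shrinking $U$, we can therefore join $w$ to every $v\in U$ by a shortest path $c_v$, all these paths having the same initial direction. They have a common profile $\gamma$, and $\theta=\gamma\circ\rho$ at all of their points. By Lemma \ref{lem:billiard}(1), the final direction of $c_v$ is determined by $v$ and depends continuously on $v$.

\smallskip
\emph{Step 2: the last singular point.} A geodesic of length greater than $\pi$ in the smooth set has conjugate points, so it is not a shortest path. Let $t(v)$ be the last time at which $c_v$ is at a non-smooth point, and put $z(v)=c_v(t(v))$. The function $t$ is upper semicontinuous.

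For $0\leq s<\rho(v)-t(v)$, the map $v'\mapsto c_{v'}(\rho(v')-s)$ is continuous near $v$. It is injective, because shortest paths from $w$ cannot cross at a smooth point. By invariance of domain it is open. So $\theta=\gamma\circ\rho$ near each point of $c_v$ after time $t(v)$, and Lemma \ref{lem:billiard}(2) shows that $\gamma$ is a billiard path on $[t(v),\rho(v)]$.

The type of $z(v)$ is an end. Otherwise, by Lemma \ref{lem:billiard}(1) and (L3), $\Sigma_{z(v)}$ would be the suspension of a round sphere, and $z(v)$ would be smooth. So $T$ is an interval, and $t$ takes finitely many values once $U$ is small. Shrinking $U$ around a minimum of $t$, we may assume that $t\equiv t_0$. Then $z$ is continuous, and after shrinking again it takes values in a single open cell $Z$, of dimension $j$.

\smallskip
\emph{Step 3: the family is orthogonal to $Z$.} At points of $Z$ the space of directions is $S^{j-1}*\Lambda$, where $\Lambda\neq S^0$. The forward direction of $c_v$ at $z(v)$ is not tangent to $Z$. Its normal part $n(v)$ lies in a $(k-j-1)$-dimensional manifold part of $\Lambda$. Its tangential part depends only on $z(v)$, because the direction is antipodal to that of every shortest path from $z(v)$ to $w$.

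Hence $v\mapsto(z(v),n(v),\rho(v))$ is a continuous injection between $k$-manifolds, so it is open. In particular $\rho=t_0$ on an open subset of $Z$, and this forces the shortest paths $c_v$ to cross $Z$ orthogonally. For fixed $z=z(v)$, an open subset of $\Lambda$ is antipodal to the backward direction of $c_v$. By Lemma \ref{lem:transitive}, $z$ is a pole if $j=0$. In all cases $\gamma$ is even about $t_0$, so that
\begin{equation}\label{eq:fixed}
\gamma(t_0+\pi/2)=\gamma(t_0-\pi/2)=\gamma(t_0+\pi/2)^* .
\end{equation}
Assume that $j\geq1$. We will show that $\gamma(t_0+\pi/2)$ is an end. Then $*$ is trivial by \eqref{eq:fixed}, which is a contradiction.

\smallskip
\emph{Step 4: developing.} Fix $v$, and let $x=c_v(t_0+\varepsilon)$ with $\varepsilon$ small. Identify a small ball around $x$ with a ball in the round sphere $S^k$. For a geodesic $c$ issuing from $x$, let $\hat c$ be the great circle with the same initial direction. Define $\hat\theta:S^k\to T$ by $\hat\theta(\hat c(t))=\theta(c(t))$. This is well defined by Lemma \ref{lem:profile}, and $\hat\theta(-y)=\hat\theta(y)^*$.

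Let $y=\hat c(t)$ and $y'=\hat c'(t')$, with $0<t,t'<\pi$. By (L2) and the triangle inequality, the distance from $c(t-\pi)$ to $c'(t')$ differs from $\pi$ by at most $|yy'|$. So $\hat\theta$ is $1$-Lipschitz, by \eqref{eq:shadow}. Conversely, let $t\leq\pi/2$, and let $A$ be a type at distance $s<\pi/2$ from $\hat\theta(y)$. Some point of $A$ is at distance $s$ from $c(t)$. By (L2), the corresponding point of $S^k$ is at distance at most $s$ from $y$. By antipodal symmetry the same holds for every $y$. So $\hat\theta$ is a submetry.

The cell $Z$ develops into a great $j$-sphere $\hat Z$. Consider the arcs $s\mapsto\cos s\cdot z+\sin s\cdot e$, where $(z,e)$ ranges over a small open subset of $\hat Z\times\hat Z^\perp$ that contains the parameters of the arc through $x$. Near $s=\varepsilon$ these arcs are horizontal, and $\hat\theta$ depends only on $s$. We claim that they project to one billiard path up to $s=\pi/2$.

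They stay horizontal through values that are not ends, since the two horizontal directions there are opposite. Suppose that they reach an end at $s_0<\pi/2$. Their points at that time form a smooth hypersurface $H$ in a fibre. Approach a point $y\in H$ from the far side of $H$ by points outside that fibre. From each of these points issues a horizontal segment of a fixed length that moves away from the end, and so misses $H$. In the limit we obtain a horizontal segment issuing from $y$. It is orthogonal to $H$ and lies on the far side, so it continues the arc. This proves the claim.

Since $j\geq1$, arcs with the same $e$ and different $z$ meet at $e$. They give distinct horizontal directions at $e$ that go the same way in $T$. This is possible only if $\hat\theta(e)$ is an end. For the arc through $x$ we have $\hat\theta(e)=\gamma(t_0+\pi/2)$, which completes the proof.
\end{proof}

\subsection{Links with a pole}

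Suppose now that $*$ is non-trivial and that $q$ is a pole, with profile $\gamma$. By Lemma \ref{lem:interval} we have $T=[0,\ell]$, with $\theta(q)$ an end, and $*$ exchanges the two ends. Since $\theta=\gamma(|q\,\cdot\,|)$, Lemma \ref{lem:billiard}(2) shows that $\gamma$ is a billiard path on $[0,\pi]$, and hence on $\R$. As $\gamma(\pi)=\gamma(0)^*$, we get
\[
\pi=m\ell\quad\text{with $m$ odd}.
\]
All of this applies to every pole.

\begin{lem}\label{lem:nobranch}
A geodesic $c$ issuing from a pole $q$, in a direction that is not isolated in $\Sigma_q$, does not branch at any time in $(0,\pi)$.
\end{lem}

\begin{proof}
Let $t<\pi$ be the first branching time. Put $x=c(t)$, and let $\zeta$ be the backward direction at $x$. By Lemma \ref{lem:billiard}(1), $t$ is a multiple of $\ell$, so $t\neq\pi/2$. By (L3), the transverse structure of $L$ is constant along $c|_{(0,t)}$. So $c|_{[0,t]}$ bounds a round two-dimensional strip $H$, swept out by geodesics issuing from $q$. At $x$, this strip determines a geodesic of $\Sigma_x$ issuing from $\zeta$. Extend it to a point $\xi$ with $|\zeta\xi|=\pi/2$.

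Since $\theta=\gamma(|q\,\cdot\,|)$, the first variation formula shows that the horizontal directions at $x$ are $\zeta$ and its antipodes. All of these are at distance at least $\pi/2$ from $\xi$. Let $\eta$ be an antipode of $\zeta$. The antipodes of $\eta$ have the same profile as $\zeta$, so they are horizontal. If $|\eta\xi|>\pi/2$, one of them would be at distance less than $\pi/2$ from $\xi$. Hence $|\eta\xi|=\pi/2$.

Take two distinct antipodes of $\zeta$. The shortest paths from $\zeta$ through $\xi$ to these antipodes separate at a point $\xi'$ with $\pi/2\leq|\zeta\xi'|<\pi$. They span two small round half-discs at $x$. Both extend $H$, and they separate along the segment $R$ issuing from $x$ in the direction $\xi'$. The geodesics from $q$ that lie in $H$ and are close to $c$ cross $R$, and they branch there.

Develop $H$ and one half-disc into $S^2$. Then $R$ is an arc of a great circle through a point at distance $t\neq\pi/2$ from $q$, so the distance from $q$ is not constant on $R$. Therefore some geodesic issuing from $q$ branches at a time that is not a multiple of $\ell$. This contradicts Lemma \ref{lem:billiard}(1).
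\end{proof}

We can now describe $L$. Let $q$ be a pole, and let $\Lambda$ be a component of $\Sigma_q$.

If $\Lambda$ is a point, follow the corresponding geodesic up to the first point whose space of directions is not $S^0$. That point is a branch point, so we obtain an \emph{arc} between poles.

If $\Lambda$ has positive dimension, then by Lemma \ref{lem:nobranch} and (L3) the geodesics with directions in $\Lambda$ behave like the meridians of the suspension of $\Lambda$. As $\Lambda$ is connected, they all reach the same point $q'$ at time $\pi$. They sweep out an open set with frontier $\{q,q'\}$, whose closure we call a \emph{spindle}. The directions at $q'$ that point into the spindle form a component of $\Sigma_{q'}$, and they all have the same profile. So $q'$ is a pole, whether or not $\Sigma_{q'}$ is connected.

Since $L$ is connected, it is the union of these arcs and spindles. Choose two meridians in each spindle, with antipodal initial directions. Together with the arcs they form a graph $\mathcal G\subset L$. Take as its vertices the points whose type is an end, and let $P$ and $Q$ be the sets of vertices of type $0$ and $\ell$. Then $\mathcal G$ has the following properties.
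\begin{itemize}
\item It is bipartite, with edges of length $\ell$. The valence of a vertex $v$ is $\deg v\geq2$, and $\omega$ vanishes at all other points of $L$.
\item Its cycles have at least $2m$ edges. Indeed, an embedded cycle is either a pair of meridians or a closed geodesic of $L$.
\item The diameter of $L$ exceeds $\pi$ only if that of $\mathcal G$ does, and a shortest path of $\mathcal G$ longer than $\pi$ is a shortest path of $L$. Indeed, a spindle has diameter at most $\pi$, and paths leave it only through its two poles.
\end{itemize}

\subsection{Proof of Proposition \ref{prop:link}}

The function $g$ is constant on types, so we regard it as a function on $T$. Then $g^*(v)=g(\theta(v)^*)$. The conclusion is clear if $g$ is constant.

If $*$ is trivial, then $g=g^*$. So $\Phi=0$, and $g(v)\leq g(w)\leq g(v)$ for antipodes $v,w$.

If $L$ is a circle of length $2\pi$, there is nothing to prove. If it is a longer circle, then for small $s$ of either sign we have $g(v+s)\leq g(v)$, by comparison with $g^*(v-\pi)$ or $g^*(v+\pi)$. So $g$ is constant.

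Suppose that neither of these cases occurs. If there is no pole, there is no branch point, so $\Phi=0$. By Lemma \ref{lem:pole} the diameter is at most $\pi$, and we are done.

It remains to treat the case where there is a pole. Here
\begin{equation}\label{eq:Phi}
\Phi=\big(g(0)-g(\ell)\big)\Big(\sum_{p\in P}\omega(p)-\sum_{q\in Q}\omega(q)\Big).
\end{equation}
We count distances between vertices in edges. As $\mathcal G$ is bipartite, its diameter exceeds $\pi$ only if two vertices are at distance $m+1$. Two such vertices both lie in $P$ or both lie in $Q$.

Suppose that two vertices of $Q$ are joined by a shortest path $c$ of length $\pi+\ell$. For $0\leq a\leq b\leq\ell$ we get
\[
g(b)=g(c(\pi+b))\leq g^*(c(a))=g(a),
\]
so $g$ is non-increasing on $[0,\ell]$. In the same way, a pair in $P$ at distance $m+1$ makes $g$ non-decreasing. If both kinds of pair exist, $g$ is constant. By symmetry, we may therefore assume that any two vertices of $P$ are at distance at most $m-1$.

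Let $p\in P$ and $q\in Q$ be at distance $m$. Every edge at $q$ begins a shortest path to $p$. Since there are no short cycles, different first edges give different last edges. Hence
\begin{equation}\label{eq:deg}
\deg p\geq\deg q,
\end{equation}
and the inequality is strict if some neighbour of $p$ is at distance $m+1$ from $q$.

Choose an edge uniformly at random and orient it from $Q$ to $P$. Continue with $m-1$ steps of the non-backtracking random walk. This produces a shortest path from some $q\in Q$ to some $p\in P$, and every pair at distance $m$ occurs with positive probability. The walk preserves the uniform measure on oriented edges, so the last edge is uniform too. If $\mathcal G$ has $E$ edges, it follows that
\[
\sum_{p\in P}\omega(p)-\sum_{q\in Q}\omega(q)=E\cdot\mathbb E\,[\deg p-\deg q]\geq0 .
\]

If no two vertices of $Q$ are at distance $m+1$, then this difference vanishes by symmetry. So $\Phi=0$, the diameter of $L$ is at most $\pi$, and we are done. Otherwise the difference is positive, by the strict case of \eqref{eq:deg}, and $g$ is non-increasing. By \eqref{eq:Phi} we get $\Phi\geq0$, with equality only if $g$ is constant. \qed

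\section{Constant slopes}

\subsection{Parallel slopes}

We say that \emph{$h$ is parallel on a simplex $\tau$} if there is a function $h_\tau$ on the tangent bundle of the closed simplex that is invariant under parallel transport, is convex on each fibre, and satisfies
\[
h^+(v)=h_\tau(v),\qquad h^-(v)=h_\tau(-v)\qquad\text{for all }x\in\tau,\ v\in C_x\tau .
\]

\begin{lem}\label{lem:parallel}
Let $\sigma$ be a maximal simplex. If the slope is constant along every geodesic segment in the interior of $\sigma$, then $h$ is parallel on $\sigma$.
\end{lem}

\begin{proof}
The interior of $\sigma$ is open in $X$. There, each $b_n$ is differentiable, and $h:=h^+=\max_n(-db_n)$ is convex on each tangent space. By hypothesis, $u(x,\exp_xv)=h(v)$ for short vectors $v\in T_x\sigma$. So $h$ is locally Lipschitz.

Fix a unit vector $v$ at $x$, and a short segment through $x$ that is tangent to $v$. Choose $n\in N$ realizing the value of $u$ at its endpoints. As the slope is constant, $b_n$ is affine on the segment. So the rays from the segment to $n$ sweep out a flat half-strip, possibly degenerate \cite[Proposition II.9.3]{BH}. Hence $\nabla b_n$ is parallel along the segment.

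Let $x_s$ be a smooth curve with $x_0=x$, let $v_s$ be the parallel transport of $v$, and let $y_s=\exp_{x_s}(rv_s)$. By the Jacobi equation, the velocity of $y_s$ at $s=0$ differs by $O(r^2)$ from the parallel transport of the velocity of $x_s$. Therefore
\[
r\,h(v_s)=u(x_s,y_s)\geq b_n(x_s)-b_n(y_s)\geq r\,h(v)-O(r^2)|s|-o(s).
\]
Dividing by $r$ and letting $r\to0$, we get $h(v_s)\geq h(v)-o(s)$. This holds at every point of the curve. So the Lipschitz function $s\mapsto h(v_s)$ has zero derivative wherever it is differentiable, and it is constant.

Thus $h$ is invariant under parallel transport, and it extends to a function $h_\sigma$ on the closed simplex. For a vector at a boundary point that points into the interior, the required identities follow from the one-sided continuity of $\varphi^\pm$. They extend to all of $C_x\sigma$ by continuity.
\end{proof}

\subsection{The induction}

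We prove the following statement $\mathcal P(d)$ by descending induction on $d$.
\begin{enumerate}
\item[(a)] $h$ is parallel on every maximal simplex of dimension greater than $d$.
\item[(b)] $h$ is parallel on every $d$-simplex $\tau$ with $\omega(\tau)\neq0$.
\item[(c)] The slope is constant along every geodesic that misses the $(d-1)$-skeleton and the maximal $d$-simplices.
\end{enumerate}
For $d=\dim X$ the statement is empty, and $\mathcal P(0)$ contains Theorem \ref{thm:slope}. From now on we assume $\mathcal P(d+1)$.

Let $x$ be an interior point of a $d$-simplex $F$, and let $f\in T_xF$ and $r>0$. For $v\in\Lk_x$ put
\[
g(v)=h^+(f+rv),\qquad g^*(v)=h^-(-f+rv).
\]
By \eqref{eq:mono}, $g(v)\leq g^*(w)$ for antipodes $v,w$.

\begin{lem}\label{lem:develop}
Let $c:[0,\pi]\to\Lk_x$ be a geodesic.
\begin{enumerate}
\item We have $g(c(\pi))=g^*(c(0))$.
\item Suppose that $c(0)$ points into the interior of a maximal simplex $\sigma$. Let $\hat c$ be the great circle with the same initial data in the normal space of $F$ in $\sigma$. Then $g(c(t))=h_\sigma(f+r\hat c(t))$ for all $t$.
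\end{enumerate}
\end{lem}

\begin{proof}
Normalize so that $|f|^2+r^2=1$. The product of $T_xF$ with the cone over $c$ is a flat half-space in $C_x$.

For (1), consider the line $\lambda(s)=c(\pi/2)+s(f+rc(\pi))$ in this half-space, and fix a large $S$. Join $e_x(\varepsilon\lambda(-S))$ to $e_x(\varepsilon\lambda(S))$ by a geodesic of $X$. After rescaling, these geodesics converge to $\lambda|_{[-S,S]}$ as $\varepsilon\to0$. So for small $\varepsilon$ they miss $F$ and the maximal $(d+1)$-simplices, and they have constant slope by $\mathcal P(d+1)$. Since $u$ is $1$-Lipschitz in each variable, the slope of the second half is $g(c(\pi))+O(1/S)+o(1)$. Likewise, the slope of the first half is $g^*(c(0))+O(1/S)+o(1)$. Letting $\varepsilon\to0$ and then $S\to\infty$ gives (1).

For (2), take $t<\pi$ and argue in the same way with $\lambda(s)=c(0)+s(f+rc(t))$, for $0\leq s\leq S$. The slope is $g(c(t))+O(1/S)+o(1)$. The approximating geodesics start in the interior of $\sigma$, with directions converging to $f+r\hat c(t)$. So their slope also converges to $h_\sigma(f+r\hat c(t))$. The case $t=\pi$ follows by continuity.
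\end{proof}

A $(d+1)$-simplex $\tau\supset F$ determines a vertex $\nu_\tau$ of $\Lk_x$, namely its inward unit normal. We have $\omega(\nu_\tau)=\omega(\tau)$, and $\nu_\tau$ is isolated exactly when $\tau$ is maximal. Define
\[
\psi(F,\tau)=\int_F\ \int_{|f|^2+r^2=1,\ r>0}\big(g(\nu_\tau)-g^*(\nu_\tau)\big)\,r .
\]
The integrals are taken with respect to Riemannian volume, which is counting measure in dimension zero. The function $\psi$ is $G$-invariant.

\subsection{Disconnected links}

\begin{lem}\label{lem:disconnected}
Suppose that $\Lk_x$ is disconnected, and let $I$ be its set of isolated points. Then $\sum_{v\in I}(g(v)-g^*(v))\leq0$. If equality holds, then $g(v)=g^*(w)$ for all antipodes $v,w$, and unless $\Lk_x=S^0$, the functions $g$ and $g^*$ are equal to the same constant.
\end{lem}

\begin{proof}
If $\Lk_x=I$, sum the inequalities $g(v)\leq g^*(w)$ over all ordered pairs of distinct points. In the case of equality each of them is an equality, and this forces constancy when $|I|\geq3$.

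Otherwise, by Lemma \ref{lem:develop}(1), $g$ and $g^*$ take the same values on each component of positive dimension. If $v\in I$, all these values lie between $g(v)$ and $g^*(v)$. This gives the inequality, and also the equality case when $I\neq\emptyset$. If $I=\emptyset$, every value taken on one component is at most every value taken on another. So all values coincide.
\end{proof}

Let $\sigma$ be a maximal $(d+1)$-simplex. Geodesics in its interior are geodesics of $X$, so none of them stays in $\sigma$ forever. Almost all of them enter and leave transversally through open facets. By Liouville's theorem, the map from entry vectors to exit vectors preserves the measure used in the definition of $\psi$. Hence $\sum_{F\subset\sigma}\psi(F,\sigma)$ is the integral, over all geodesics crossing $\sigma$, of the initial slope minus the final slope. In particular it is non-negative.

On the other hand, by Lemma \ref{lem:disconnected}, the sum of $\psi(F,\sigma)$ over the maximal $(d+1)$-simplices $\sigma\supset F$ is non-positive for each $F$. By \eqref{eq:mtp}, all these sums vanish.

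So the slope is constant along almost every geodesic in the interior of $\sigma$, and along all of them by continuity of $u$. Lemma \ref{lem:parallel} gives part (a) of $\mathcal P(d)$. Together with $\mathcal P(d+1)$, we conclude that
\begin{equation}\label{eq:offskeleton}
\text{the slope is constant along geodesics missing the $d$-skeleton.}
\end{equation}
The functions $g$ and $g^*$ now depend continuously on $(x,f,r)$. So the equality case of Lemma \ref{lem:disconnected} holds everywhere. Interior points of $d$-simplices with disconnected link are therefore balanced.

To prove part (b), let $\omega(F)\neq0$, and let $\sigma\supset F$ be maximal. We have just seen that $g=g^*$ is constant on $\Lk_x$. Using Lemma \ref{lem:develop}(2) when $\dim\sigma>d+1$, we see that $h_\sigma(f+n)$ depends only on $f$ and on the length of the normal vector $n$. By convexity,
\[
h_\sigma(f+n)\geq h_\sigma(f)\qquad\text{for all }f\in T_xF,\ n\perp T_xF .
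\]
Let $y_s$ be a vector field along a curve in $F$ that is parallel for the metric of $F$. Its covariant derivative in $\sigma$ is normal to $F$. So $h_\sigma(y_{s+\delta})\geq h_\sigma(y_s)-o(\delta)$ for every $s$. As in Lemma \ref{lem:parallel}, $h_\sigma(y_s)$ is constant. This proves (b).

\subsection{Connected links}

Let $\tau$ be a $(d+1)$-simplex with $\omega(\tau)\neq0$. By $\mathcal P(d+1)$, the vector field
\[
V_\tau(x)=\int_{y\in T_x\tau,\ |y|=1}h_\tau(y)\,y
\]
is parallel on $\tau$, so it has no divergence. Its inward flux through a facet $F$ is $\psi(F,\tau)$. Hence
\[
\sum_{F\subset\tau}\omega(\tau)\,\psi(F,\tau)=0 .
\]

Now fix $F$. The sum $\sum_{\tau\supset F}\omega(\tau)\psi(F,\tau)$ is the integral of $r\,\Phi$, where
\[
\Phi=\sum_{v\in\Lk_x}\omega(v)\big(g(v)-g^*(v)\big).
\]
If $\Lk_x$ is empty or disconnected, then $\Phi=0$, because either $\omega=0$ or $g=g^*$. If $\Lk_x$ is connected, Lemma \ref{lem:develop}(1) allows us to apply Proposition \ref{prop:link}, and $\Phi\geq0$. By \eqref{eq:mtp} and continuity, $\Phi=0$ for all $F$, $x$, $f$ and $r$.

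By the equality case of Proposition \ref{prop:link}, $g(v)=g^*(w)$ for all antipodes. Letting $r\to0$ covers the vectors tangent to $F$. We have proved that every interior point of a non-maximal $d$-simplex is balanced.

\subsection{Geodesics tangent to a face}

It remains to prove part (c). Jumps of the slope are now excluded. However, a geodesic can follow a curved face during a set of times of positive measure, and the slope might decrease continuously there.

The question is local. So let $c$ be a geodesic that meets the $d$-skeleton only in the interior of one non-maximal $d$-simplex $F$. The function $\varphi=\varphi^+$ is continuous. By \eqref{eq:offskeleton}, it is locally constant outside the set $K$ of accumulation points of $c^{-1}(F)$. For $t\in K$, one of the two directions of $c$ is tangent to $F$, and hence so is the other. Write $y(t)\in T_{c(t)}F$ for the velocity. Then
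\[
\varphi(t)=h_\sigma(y(t))\qquad\text{for every maximal }\sigma\supset F .
\]

\begin{lem}\label{lem:polar}
The map $y$ is locally Lipschitz on $K$. For almost every $t\in K$ and every maximal $\sigma\supset F$, its covariant derivative $\kappa_\sigma$ in $\sigma$ satisfies $\langle\kappa_\sigma,n\rangle\leq0$ for all $n\in C_{c(t)}\sigma$.
\end{lem}

\begin{proof}
Let $t\in K$ and $x=c(t)$. Take a unit vector $n$ in the interior of $C_x\sigma$, and let $z=\exp_x(\delta n)$ with $\delta$ small. For $x'\in F$ near $x$, the Riemannian geodesic of $\sigma$ from $x'$ to $z$ lies in the interior of $\sigma$ apart from its origin. So it is a geodesic of $X$. Therefore $\chi=d(z,\cdot)^2$ agrees near $x$, on $F$, with the smooth squared distance function of $\sigma$. By the $\CAT(0)$ inequality, the function
\[
t'\longmapsto(\chi\circ c)'(t')-2t'=d\chi(y(t'))-2t'
\]
is non-decreasing on $K$ near $t$.

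Choose finitely many points $z$ whose differentials $d\chi$ positively span the cotangent space of $F$ near $x$. In coordinates, each of them satisfies $d\chi(y(t'')-y(t'))\geq-C(t''-t')$ for $t'<t''$ in $K$. So $y$ is Lipschitz near $t$.

Now let $t$ be a density point of $K$ at which $y$ is differentiable. At $x$, the gradient of $\chi$ in $\sigma$ is $-2\delta n$, and its Hessian on unit vectors is $2+O(\delta^2)$. Differentiating along $K$ gives
\[
2+O(\delta^2)-2\delta\langle\kappa_\sigma,n\rangle\geq2 .
\]
Letting $\delta\to0$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:subgradient}
Let $x$ be an interior point of $F$ and let $y\in T_xF$. There are a maximal simplex $\sigma\supset F$ and a subgradient $a$ of $h_\sigma$ at $y$ such that $-a\in C_x\sigma$.
\end{lem}

\begin{proof}
Among all pairs $(\sigma,a)$, choose one that maximizes the length $\rho$ of the component $a^\perp$ normal to $F$. If $-a\in C_x\sigma$ we are done, so assume not. Then $\rho>0$, and there is $v\in\Lk_x$ such that
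\[
h^+(y+rv)=h_\sigma(y+ra^\perp/\rho)\geq h_\sigma(y)+r\rho\qquad\text{for all }r>0 .
\]
Indeed, if $\dim\sigma=d+1$ we take $v=\nu_\sigma$, and otherwise we use Lemma \ref{lem:develop}(2).

Let $w$ be an antipode of $v$, pointing into a maximal simplex $\sigma'$. Since $x$ is balanced,
\[
h_{\sigma'}(y-rw)=h^-(-y+rw)=h^+(y+rv)\geq h_{\sigma'}(y)+r\rho .
\]
So some subgradient $a'$ of $h_{\sigma'}$ at $y$ satisfies $\langle a',-w\rangle\geq\rho$. By maximality, $a'^\perp=-\rho w$. Hence $-a'\in C_x\sigma'$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:slope}]
By Lemma \ref{lem:polar}, $\varphi$ is locally Lipschitz on $K$. It is continuous, and locally constant outside $K$, so it is locally Lipschitz everywhere. At almost every $t\in K$, choose $\sigma$ and $a$ as in Lemma \ref{lem:subgradient}, for $y=y(t)$. Since $h_\sigma$ is parallel and convex, Lemma \ref{lem:polar} gives
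\[
\varphi'(t)\geq\langle a,\kappa_\sigma\rangle\geq0 .
\]
As $\varphi$ is non-increasing, it is constant. This proves part (c) of $\mathcal P(d)$ and completes the induction.
\end{proof}

\section{Rigidity and free subgroups}

We finish with the two applications. A geodesically complete $\CAT(0)$ Riemannian polyhedron with a cocompact group of automorphisms is a cocompact Hadamard space in the sense of \cite{stadler}: it is locally compact, geodesically complete and $\CAT(0)$.

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Let $Y$ be a cocompact Hadamard space, and let $H$ be a group of isometries of $Y$ that satisfies the duality condition. By \cite[Theorem B]{stadler}, either the geodesic flow of $Y$ has a dense orbit modulo $H$, or $Y$ is a Riemannian symmetric space, a Euclidean building or a non-trivial product. By \cite[Theorem C]{stadler}, if the Tits boundary of $Y$ contains a non-empty relatively compact open set, the first alternative can be replaced by the existence of an $H$-periodic geodesic of rank one. By Theorem \ref{thm:duality}, both statements apply to $Y=X$ and $H=G$.
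\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tits}]
The image of $\Gamma$ in $\Aut(X)$ is discrete, so $\Gamma$ satisfies the duality condition by Theorem \ref{thm:duality}.

Suppose that $X$ contains a geodesic of rank one. If $\bd X$ has only two points, then $X$ is a line and $\Gamma$ is virtually cyclic. Otherwise we apply \cite[Theorem III.3.5]{ballmann}: a group satisfying the duality condition on a proper $\CAT(0)$ space that has a geodesic of rank one and more than two boundary points contains a non-abelian free group.

Suppose that $\Gamma$ has finite Morse rank. By \cite[Theorem E]{stadler}, a group of finite Morse rank that acts geometrically on a Hadamard space and satisfies the duality condition is virtually abelian or contains a non-abelian free group.
\end{proof}

\begin{rem}
The first hypothesis of Theorem \ref{thm:tits} can be checked locally. It holds as soon as the link of one vertex has diameter greater than $\pi$. Indeed, a flat half-plane bounded by a line through that vertex would give a path of length $\pi$ between the two directions of the line.
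\end{rem}

\end{document}
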